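\documentclass[10pt]{scrartcl}
\usepackage{fullpage,amsmath,amsthm,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bV}{\mathbb V}
\newcommand{\bG}{\mathbf G}
\newcommand{\bD}{\mathbf D}
\newcommand{\co}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
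\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fX}{\mathfrak X}
\newcommand{\sT}{\mathsf T}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\tD}{\widetilde\Delta}
\newcommand{\tN}{\widetilde\nabla}
\newcommand{\tP}{\widetilde P}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\pdR}{\mathrm{pdR}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
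\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Coh}{Coh}

\begin{document}
\title{The locally analytic socle conjecture for quasi-split groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We prove Breuil's locally analytic socle conjecture, in regular weight and for regular refinements, for definite reductive groups of any type that are quasi-split at $p$, whenever the expected Galois representations exist. We also compute the multiplicities of the companion constituents and of the overconvergent eigenforms. The proof does not use patching.
\end{abstract}
\tableofcontents

\section{Introduction}
Let $\bG$ be a connected reductive group over $\Q$ whose arithmetic subgroups are finite (for instance, with $\bG(\mathbb R)$ compact), and suppose that $\bG$ is quasi-split over $\Q_p$. Let $G=\bG(\Q_p)$, let $W$ be the absolute Weyl group with longest element $w_0$, and let $\Pi$ be the Banach space of $p$-adic automorphic forms of some tame level. Consider an automorphic representation of weight $\lambda$, with system of Hecke eigenvalues $\fm$, whose component at $p$ is an irreducible principal series $(\Ind_{\overline B}^G\chi)^\infty$. For $w\in W$, Emerton's construction \cite{Em2} gives a closed subrepresentation
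\[
C_w:=I_{\overline B}^G(\chi z^{ww_0\cdot\lambda})\subseteq(\Ind_{\overline B}^G\chi z^{ww_0\cdot\lambda})^{\an}.
\]
For split groups these are the representations of Orlik--Strauch \cite{OS} attached to $\chi$ and to the simple highest weight modules. The representation $C_{w_0}$ is locally algebraic, and the others are called its \emph{companions}. On the Galois side, the de Rham module of the representation $\rho_\fm$ carries two flags:
\begin{itemize}
\item the \emph{refinement} determined by $\chi$,
\item the \emph{Hodge flag}.
\end{itemize}
Let $w_x\in W$ be their relative position. The socle conjecture, made by Breuil \cite{Br} for general linear groups, predicts that
\begin{equation}\label{conj}
\Hom_G(C_w,\Pi^{\an}[\fm])\neq0\iff w\geq w_x .
\end{equation}

For modular curves, the companion was constructed by Breuil--Emerton \cite{BE}. For unitary groups with $G$ a product of general linear groups, (\ref{conj}) was proved under the Taylor--Wiles hypotheses by Ding \cite{Di1} in two variables and by Breuil--Hellmann--Schraen \cite{BHS} in general; see \cite{Wu,BD,He} for extensions. Under similar hypotheses, Hellmann--Hernandez--Schraen \cite{HHS} computed the multiplicities in three variables in terms of a functor of Bezrukavnikov, and they expect the same description in any number of variables. Much less is known for other groups. Conti--Moakher--Quast \cite{CMQ} extended the local model of \cite{BHS} to split reductive groups. For $\GSp_4(\Q_p)$, Han \cite[\S 5.3]{Han} states the analogue of Breuil's conjecture and shows, under a genericity assumption, that a critical refinement produces at least one companion.

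In this paper we prove (\ref{conj}) for every $\bG$ as above (Theorem \ref{socle}). We assume that $\chi$ is regular, and that a family of Galois representations with the usual local-global compatibility exists near $\fm$ (Hypothesis \ref{Gal}). This covers, for example, unitary groups at inert primes and, through endoscopic transfer, odd orthogonal and symplectic groups (Remark \ref{examples}). There is no condition on $p$ or on the residual representation. More precisely, we show that the forms attached to a module $M$ in the BGG category $\co$ are dual to
\[
\cB_x(M)\otimes\cN ,
\]
where $\cB_x$ is a purely local exact functor with values in Cohen--Macaulay modules on a Steinberg variety, and $\cN$ does not depend on $M$ (Theorem \ref{main}). This gives the multiplicity of every $C_w$ and the dimension of every companion eigenspace (Theorem \ref{forms}). For $\GL_n$ these are the numbers that the expectation of \cite{HHS} predicts. The result also applies when $\rho_\fm$ is not de Rham, and the Bruhat order is then replaced by characteristic varieties. We do not treat singular weights.

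In \cite{BHS,HHS}, patching enlarges the eigenvariety until it is smooth over a component of the Steinberg variety. We stay on the eigenvariety and reduce everything to the walls of weight space. Along a wall $h=0$, the map from the family of Verma modules to the family of dual Verma modules degenerates. We show that on automorphic forms its image is generated by $h/b$, where $b$ is an entry of Fontaine's nilpotent operator. On the eigencurve this division is the computation by which Ding \cite[Thm.~4.2]{Di2} finds the pole of Emerton's adjunction at a critical point. A purity theorem (Theorem \ref{purity}), proved with the affine braid group action of Bezrukavnikov--Riche \cite{BR}, then shows that nothing further happens in higher codimension. The map to the Steinberg variety comes from \cite{BHS}, the use of the deformed category $\co$ in this subject from \cite{HHS}, and localisation at the walls from \cite{So,Fie}.

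Section \ref{s2} collects what we need on eigenvarieties. Section \ref{s3} is geometric and contains the purity theorem. In \S\ref{s4} we map the eigenvariety to the Steinberg variety and study Fontaine's operator along the walls. The main results are proved in \S\ref{s5}.

\subsection{Notations}
Fix a Borel subgroup $\mathbf B=\mathbf T\mathbf N$ of $\bG_{\Q_p}$, with groups of points $B,T,N$, and let $\overline B$ be the opposite of $B$. Let $K/\Q_p$ be a finite Galois extension splitting $\mathbf T$. The coefficient field $E$ is a finite extension of $K$, which we enlarge without comment. Write $\fg,\fb,\ft,\fn$ for the Lie algebras over $E$, and $X^*$ for the character lattice of $\mathbf T_E$. For $\mu\in X^*$, $z^\mu$ is the corresponding character of $T$. Roots are absolute roots, $\varrho$ is half the sum of the positive ones, and $w\cdot\mu=w(\mu+\varrho)-\varrho$.

The dual group $\widehat G$ has Lie algebra $\widehat\fg$, with Borel subalgebra $\widehat\fb$ and Cartan subalgebra $\ft^*$. Let $S$ be the completed local ring of $\ft^*$ at $0$, with maximal ideal $\fm_S$. For a root $\beta$, let $h_\beta\in\ft\subset S$ be its coroot. Put $Z=S\otimes_{S^W}S$, an $S$-algebra through the first factor. Points of $\Spec Z$ are pairs $(\kappa_1,\kappa_2)$, and $S_w$ is the quotient of $Z$ defined by $\kappa_1=w\kappa_2$. The words \emph{torsion} and \emph{generically} always refer to $S$.

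\section{Eigenvarieties}\label{s2}
\subsection{$p$-adic automorphic forms}
Fix a compact open subgroup $U^p\subset\bG(\mathbb A^{\infty,p})$ and put
$\Pi=\mathcal C(\bG(\Q)\backslash\bG(\mathbb A^\infty)/U^p,E)$.
Its restriction to a small compact open subgroup $G_0\subset G$ is a finite sum of copies of $\mathcal C(G_0,E)$. Let $\cH$ be the completed Hecke algebra generated by the spherical operators at some set of places where $U^p$ is hyperspecial. We assume that $\cH$ is noetherian, and let $\fX$ be its rigid generic fibre.

Let $T_0\subset T$ be the maximal compact subgroup, $N_0\subset N$ a compact open subgroup normalised by $T_0$, and $T^+=\{g\in T: gN_0g^{-1}\subseteq N_0\}$. We let $g\in T^+$ act on $N_0$-invariants by
\[
U_g=\sum_{u\in N_0/gN_0g^{-1}}ug .
\]
Thus our Jacquet module $J_B$ is that of \cite{Em1} twisted by the inverse of the modulus character. Fix $g_0\in T^+$ with $|\beta(g_0)|<1$ for all $\beta>0$. Let $\mathcal T$ and $\mathcal T_0$ be the rigid spaces of characters of $T$ and $T_0$. The following facts are standard; see \cite[\S 4.2]{Em1}, \cite[\S\S 2.3, 3.2]{Em3}, \cite[\S 3]{Lo} and \cite[\S 3]{BHS1}.

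\begin{theorem}\label{std}
(1) The dual of $J_B(\Pi^{\an})$ is the space of sections of a coherent sheaf $\cM$ on $\fX\times\mathcal T$. Let $\cE$ be its schematic support. If $(\fm,\delta)\in\cE$, then $|\delta(g_0)|\leq1$.

(2) Every $y\in\cE$ has a basis of affinoid neighbourhoods $\cV$, each finite over a polydisc $\cW\subset\mathcal T_0$, such that $\cM(\cV)$ is free over $\co(\cW)$ and $y$ is the only point of $\cV$ of its weight.

(3) For $a\in E^\times$, each eigenspace of $T_0$ in $(\Pi^{\an})^{N_0}$ is the direct sum of a finite dimensional space on which $U_{g_0}-a$ is nilpotent and a space on which it is bijective.

(4) The locally algebraic vectors of $\Pi$ are semisimple under $G\times\cH$.
\end{theorem}

A point of $\cE$ is \emph{classical} if it occurs in the Jacquet module of the locally algebraic vectors. Whenever we write a character of $T$ as $\psi z^\mu$, it is understood that $\psi$ is smooth and $\mu\in X^*$.

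\subsection{Category $\co$}\label{catO}
Let $\co^\infty$ be the category of finitely generated, locally $\fb$-finite $\fg$-modules with generalised weights in $X^*$. It contains the Verma modules $\Delta(\mu)$, their duals $\nabla(\mu)$ and the simple modules $L(\mu)$. On an object $M$, the nilpotent part of the action of $\ft$ commutes with $\fg$ and defines an action of $S$. The semisimple part and $\fn$ integrate to an algebraic action of $\mathbf B$ \cite[\S 2.2]{HHS}. Hence $B$ acts on $\Hom_\fg(M,\Pi^{\an})$. The group $N$ acts smoothly, and the derivative of the action of $T$ is the action of $\ft\subset S$. For $\fm\in\fX$ and a smooth character $\psi$ of $T$, put
\[
F_{\fm,\psi}(M):=\big(\Hom_\fg(M,\Pi^{\an})^{N_0}\{\fm,\psi\}\big)^*,
\]
where the braces denote the generalised eigenspace for $\cH$ and $T^+$.

\begin{proposition}[cf. {\cite[\S 5.2]{BHS}, \cite[\S 3]{HHS}}]\label{exact}
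The functor $F_{\fm,\psi}$ is exact and takes finite dimensional values.
\end{proposition}
\begin{proof}
The functor $\Hom_\fg(-,\Pi^{\an})$ is exact on finitely generated modules, because the Banach completions $D_r(G_0,E)$ of the distribution algebra are flat over $\mathrm U(\fg)$ for a cofinal set of $r$ \cite[\S 5.2]{BHS}. This holds for any compact $p$-adic Lie group. Taking $N_0$-invariants and the generalised $\psi$-eigenspace for $T_0$ is exact, since $N_0$ acts smoothly and $T_0$ locally finitely. When $M$ is a Verma module, the resulting space has the decomposition of Theorem \ref{std}(3) with $a=\psi(g_0)$. The existence of such a decomposition is stable under kernels, cokernels and extensions, so it holds for all $M$. The finite dimensional summand is exact in $M$, and the result follows.
\end{proof}

Let $\tO$ be the deformed category $\co$ over $S$, with deformed Verma modules $\tD(\mu)$ and their duals $\tN(\mu)$. We extend $F=F_{\fm,\psi}$ by $F(M)=\varprojlim F(M/\fm_S^jM)$. By Artin--Rees this is an exact $S$-linear functor to finite $S$-modules. By the Koszul complex, it sends objects that are flat over a regular quotient of $S$ to free modules over that quotient. The completed stalk of $\cM$ at $(\fm,\psi z^\mu)$ is $F(\tD(\mu))$.

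\begin{lemma}\label{slope}
Let $y=(\fm,\psi z^\mu)\in\cE$, and let $\cV$ be a small neighbourhood as in Theorem \ref{std}(2).

(1) There is a constant $c$ such that $F_{\fm',\psi'}(L(\mu'-\gamma))=0$ for every point $(\fm',\psi'z^{\mu'})$ of $\cV$ and every sum $\gamma$ of positive roots of height $>c$.

(2) For every $c'$, the points $(\fm',\psi'z^{\mu'})$ with $\psi'|_{T_0}=\psi|_{T_0}$ and $\langle\mu',\beta^\vee\rangle>c'$ for all $\beta>0$ are Zariski dense in $\cV$. For large $c'$ they are classical and $(\Ind_{\overline B}^G\psi')^\infty$ is irreducible. Moreover $\cV$ is reduced.
\end{lemma}
\begin{proof}
If the space in (1) is non-zero, then $(\fm',\psi'z^{\mu'-\gamma})\in\cE$. Since $|\delta(g_0)|$ is bounded away from $0$ on $\cV$, Theorem \ref{std}(1) bounds the height of $\gamma$.

The weights in (2) are Zariski dense in $\cW$, which gives the density. For large $c'$, part (1) shows that $F_{\fm',\psi'}(\Delta(\mu'))=F_{\fm',\psi'}(L(\mu'))$, so the fibre of $\cM(\cV)$ at such a weight is classical. The valuation of $\psi'$ on each relative coroot is large in absolute value. Hence the inducing character is regular and avoids the poles of the Plancherel measure, so its induction is irreducible \cite[\S 5.4]{Si}. A regular character occurs at most once in the Jacquet module of an irreducible smooth representation. By Theorem \ref{std}(4), $\co(\cV)$ therefore acts semisimply on a Zariski dense set of fibres. So it is reduced, as in \cite{Ch}.
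\end{proof}

Fix a dominant $\lambda\in X^*$ and put $\lambda_w=ww_0\cdot\lambda$. We write $L_w=L(\lambda_w)$, and similarly $\nabla_w,\tD_w,\tN_w$. Let $\tO_\lambda$ be the block of these modules, and $\co_\lambda$ the usual block, formed by the objects killed by $\fm_S$. We use the following facts \cite{So,Fie,Hu}.
\begin{itemize}
\item $L_w$ occurs once in $\nabla_w$, and the other constituents are $L_v$ with $v<w$.
\item Let $\cJ$ be the category of duals of the projective objects of $\tO_\lambda$. Then $K^b(\cJ)\simeq D^b(\tO_\lambda)$, and the reductions modulo $\fm_S$ of the objects of $\cJ$ are the injectives of $\co_\lambda$. Every object of $\co_\lambda$ has a finite injective resolution.
\item Every object of $\cJ$ has an increasing filtration with quotients $\tN_{w_1},\dots,\tN_{w_k}$ which is \emph{ordered}, meaning that $w_i\not>w_j$ for $i<j$.
\item The projective cover $\tP$ of $L_1$ in $\tO_\lambda$ is self-dual, and each $\tN_w$ occurs once in its filtration. The actions of $S$ and of the centre of $\mathrm U(\fg)$ make $\tO_\lambda$ a $Z$-linear category, $Z$ acts on $\tD_w$ and $\tN_w$ through $S_w$, and $Z=\End(\tP)$.
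\item Put $\bV=\Hom(\tP,-)$. Then $\bV\tN_w\cong S_w$, and a generator is a surjection $\tP\to\tN_w$. Dually, $\tD_w$ embeds in $\tP$ with $S$-flat cokernel.
\end{itemize}

\subsection{Galois representations}
Let $H$ be a quotient of $\widehat G$ by a central subgroup, with maximal torus $T_H$ and Lie algebra $\fh$. We suppose given $\eta\in X_*(T_H)$ pairing to $1$ with all simple roots of $H$. One can always take the adjoint group and $\eta=\varrho$. For $\GL_n$ one can take $H=\GL_n$ and $\eta=(0,-1,\dots,1-n)$.

A character $\xi$ of $T_H$ is a cocharacter of $\mathbf T_K$. For a character $\delta$ of $T$ we define a character of $K^\times$ by
\[
\delta^\xi=(\delta\circ\mathrm{Nm}\circ\xi)\,\varepsilon^{\langle\eta,\xi\rangle}.
\]
Here $\mathrm{Nm}:\mathbf T(K)\to T$ is the norm and $\varepsilon$ is the cyclotomic character, of Hodge--Tate weight $1$. Uniformisers correspond to geometric Frobenius elements. Let $\cR(\delta^\xi)$ be the associated $(\varphi,\Gamma_K)$-module of rank one \cite{KPX}. For smooth $\chi$, let $\varphi_\chi:W_K\to T_H(E)$ be the homomorphism such that $\xi\circ\varphi_\chi$ is the smooth part of $\chi^\xi$. Up to a central twist, it is the restriction to $W_K$ of the parameter of $(\Ind_{\overline B}^G\chi)^\infty$. We call $\chi$ \emph{regular} if the centraliser of $\varphi_\chi$ in $H$ is $T_H$.

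\emph{From now on we fix $x=(\fm,\chi)$, with $\chi$ smooth and regular, such that at least one of the points $x_w:=(\fm,\chi z^{\lambda_w})$ lies on $\cE$, and we assume the following.}

\begin{hypothesis}\label{Gal}
There are an affinoid neighbourhood $\cU$ of $\fm$ in $\fX$ and a continuous homomorphism $\rho:\Gal_K\to H(\co(\cU))$ with the following property. Let $(\fm',\delta)$ be a classical point above $\cU$, with $\delta=\psi z^\mu$, and let $V$ be a representation of $H$, with multiset of weights $\{\xi\}$. Then:

(a) $V\circ\rho_{\fm'}$ is de Rham, with the same labelled Hodge--Tate weights as $\bigoplus_\xi\cR(\delta^\xi)$;

(b) if $\psi|_{T_0}=\chi|_{T_0}$ and $(\Ind_{\overline B}^G\psi)^\infty$ is irreducible, the representation of $W_K$ attached to $V\circ\rho_{\fm'}$ has semisimplification $V\circ\varphi_\psi$.
\end{hypothesis}

\begin{remark}\label{examples}
Let $\bG$ come from a definite hermitian form over a CM extension of a totally real field other than $\Q$, and let $\cH$ be generated at almost all split places. Suppose that each place above $p$ is split or inert, that $\chi$ is unramified at the inert ones, and that the global Galois representation attached to $\fm$ is absolutely irreducible. Then Hypothesis \ref{Gal} holds with $H=\widehat G$. Indeed, classical points have Galois representations satisfying (a) and (b), by base change \cite{La} and local-global compatibility \cite{Ca}. The ring $\cH$ is a quotient of a pseudo-deformation ring, hence noetherian. Finally, a pseudo-representation comes from a representation near an absolutely irreducible point \cite{BC}.

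The same argument applies to odd orthogonal and symplectic groups and unramified $\chi$, with $H$ adjoint, wherever endoscopic transfer to the general linear group is available \cite{Ar,Ta}. For an arbitrary group the hypothesis is part of the Langlands conjectures, and the existence of $\rho_\fm$ is needed even to state (\ref{conj}).
\end{remark}

\section{Steinberg varieties}\label{s3}
\subsection{Walls}
Let $X$ be the scheme of triples $(\nu,\fb_1,\fb_2)$, where $\fb_1,\fb_2$ are Borel subalgebras of $\widehat\fg$ containing $\nu$. We pull it back along the flat map $\Spec S^W\to\ft^*/W$, and do the same for the Grothendieck resolution $\widetilde{\fg}$ of $\widehat\fg$. The images of $\nu$ in the Cartan quotients of $\fb_1$ and $\fb_2$ give a map $(\kappa_1,\kappa_2):X\to\Spec Z$. Let $X_w$ be the closure of the locus where $(\fb_1,\fb_2)$ has relative position $w$, that is, is conjugate to $(\widehat\fb,w\widehat\fb)$.

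By \cite[Thm.~2.2.1]{BR} and \cite[\S\S 2.2--2.3]{BHS}, $X$ is a reduced local complete intersection, its irreducible components are the $X_w$, and each $X_w$ is Cohen--Macaulay and flat over $S$. Where all $h_\beta$ are invertible, the $X_w$ are disjoint and $X_w$ is defined by $\kappa_1=w\kappa_2$.

Let $\beta>0$, $h=h_\beta$ and $\fp=(h)$. Then $Z_\fp$ is a product indexed by the pairs $w_-<w_+=s_\beta w_-$. The factor of such a pair is
\[
\{(f_-,f_+)\in S_{w_-,\fp}\times S_{w_+,\fp}: f_-\equiv f_+ \bmod h\},
\]
and we put $\tau=(h,0)$. The part of $X_\fp$ above this factor is the union of $X_\pm:=X_{w_\pm,\fp}$. Let $e_\beta\in\widehat\fg$ be a root vector for $\beta^\vee$.

\begin{lemma}\label{wall}
The ideal of $X_+$ in $X_-\cup X_+$ is generated by $\tau$. At a point of $X_-\cap X_+$, the local ring is $A'/(a(h-ab))$, where $A'$ is regular local and $a$, $h-ab$ are non-associated primes of $A'$. Here $X_-$ is defined by $a=0$, we have $\tau=h-ab$, and $(\nu,\fb_2)$ is conjugate to $(\kappa_1-ab\beta+be_\beta,\;w_-\widehat\fb)$.
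\end{lemma}
\begin{proof}
We may conjugate $\fb_1$ to $\widehat\fb$. The positive roots of $\widehat\fg$ other than $\beta^\vee$ are invertible on $\kappa_1$. So $\nu$ is conjugate to some $\kappa_1+be_\beta$ by a unipotent element of the Borel subgroup, which is unique modulo the root subgroup of $\beta^\vee$. Thus $X_\fp$ is locally the product of a smooth variety and the reduced scheme of $(\kappa_1,b,\fb_2)$ with $\kappa_1+be_\beta\in\fb_2$. Such a $\fb_2$ contains the centre of the Levi subalgebra with roots $\pm\beta^\vee$. It therefore lies on the projective line joining $w_-\widehat\fb$ and $w_+\widehat\fb$ for one of our pairs. On that line it is an eigenline of
$\left(\begin{smallmatrix}h/2&b\\0&-h/2\end{smallmatrix}\right)$.
For the line spanned by $(1,-a)$ the condition is $a(h-ab)=0$, and $X_-$ is the locus $a=0$ of this chart. The functions $\tau$ and $h-ab$ agree on both components, so they are equal. The last assertion follows by passing to the basis $(1,-a),(0,1)$.
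\end{proof}

For a finite $Z$-module $V$, let $\cL(V)$ be the quotient of $V\otimes_Z\co_X$ by its torsion. Thus $\cL(Z)=\co_X$ and $\cL(S_w)=\co_{X_w}$.

\begin{lemma}\label{flag}
If $V$ has an ordered filtration $(V_i)$ with quotients $S_{w_i}$, then the $\cL(V_i)$ form a filtration of $\cL(V)$ with quotients $\co_{X_{w_i}}$.
\end{lemma}
\begin{proof}
We use induction on $i$. The map $\cL(V_{i-1})\to\cL(V_i)$ is generically injective, hence injective. Its cokernel $\mathcal C$ surjects onto $\co_{X_{w_i}}$ with torsion kernel, so we must show that $\mathcal C$ is torsion free. The sheaf $\cL(V_{i-1})$ is flat over $S$, so it is the intersection of its localisations at the height one primes $\fp$ of $S$. It therefore suffices to show that each $\mathcal C_\fp$ is torsion free.

If $\fp$ contains no $h_\beta$, then $V_{i,\fp}\to S_{w_i,\fp}$ splits. The same holds if $\fp=(h_\beta)$ and $w_i=w_-$, because $w_+$ does not occur in $V_i$. If $w_i=w_+$, then $\mathcal C_\fp$ is a quotient of $S_{w_+}\otimes_Z\co_{X_\fp}$, which is $\co_{X_+}$ by Lemma \ref{wall}. In every case $\mathcal C_\fp=\co_{X_{w_i,\fp}}$.
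\end{proof}

In particular, taking $V=Z=\bV\tP$, we see that $\co_X$ is filtered by the $\co_{X_w}$, with last quotient $\co_{X_{w_0}}$.

\subsection{Syzygies and purity}
We now move an arbitrary $w$ to the last place. The construction is that of the tilting bundles of \cite{BM}, and the resulting filtration is the analogue of the filtration of projective modules by baby Verma modules in positive characteristic.

\begin{proposition}\label{syz}
For every $w\in W$ there is, locally on $X$, an exact sequence
$0\to\mathcal Y\to\co_X^{\oplus k}\to\co_{X_w}\to0$
in which $\mathcal Y$ has a finite filtration with quotients of the form $\co_{X_v}$.
\end{proposition}
\begin{proof}
Step (a). Let $\Lambda$ be the weight lattice of the root system of $\widehat\fg$, and $\widetilde W=W\ltimes\Lambda$, with elements $we^\xi$. We normalise the length so that $\ell(we^\xi)=\ell(w)+\ell(e^\xi)$ for dominant $\xi$. Then $\ell(e^\xi w_0)=\ell(e^\xi)-\ell(w_0)$ if $\xi$ is also regular. The extended affine braid group is generated by elements $\sT_u$, $u\in\widetilde W$, with $\sT_u\sT_{u'}=\sT_{uu'}$ when the lengths add. It receives a homomorphism $\xi\mapsto\theta_\xi$ from $\Lambda$ with $\theta_\xi=\sT_{e^\xi}$ for dominant $\xi$.

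For $u=we^\xi$ put $\sZ_u=\sT_w\theta_\xi$. If $\zeta$ is sufficiently dominant, then $\sZ_u\theta_\zeta=\sT_{ue^\zeta}$. Hence, for $\omega$ of length zero and any simple reflection $s$ of $\widetilde W$,
\begin{equation}\label{braid}
\sZ_{\omega u}=\sT_\omega\sZ_u,\qquad \sZ_{su}=\sT_s^{\pm1}\sZ_u,
\end{equation}
with the sign $+$ when $\ell(sue^\zeta)>\ell(ue^\zeta)$ for sufficiently dominant $\zeta$.

Step (b). The category $D^b\Coh(X)$ is monoidal under convolution $*$, with unit $\co_{X_1}$. By \cite[Thms.~1.3.1, 2.2.1]{BR}, there is a homomorphism $\cK$ from the braid group to the group of classes of invertible objects, such that $\cK(\sT_w)=\co_{X_w}$ for $w\in W$ and $\cK(\theta_\xi)$ is a line bundle on the diagonal $X_1$. So $\cK(\sZ_{we^\xi})$ is a line bundle on $X_w$. For a simple reflection $s\in W$, the sheaf $\Xi_s=\co_{X_1\cup X_s}$ lies in distinguished triangles
\begin{equation}\label{tri}
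\cK(1)\to\Xi_s\to\cK(\sT_s),\qquad \cK(\sT_s^{-1})\to\Xi_s\to\cK(1);
\end{equation}
see \cite[Lem.~1.5.1]{BR} and \cite[\S 5.3]{Ri}. For the other simple reflections $s$, the element $\sT_s$ is conjugate in the braid group to some $\sT_{s'}$ with $s'\in W$ simple \cite[\S 2.1]{BM}, \cite[\S 6.1]{Ri}. Conjugating $\Xi_{s'}$ gives an object $\Xi_s$ with triangles (\ref{tri}).

Let $\cF$ be the class of sheaves that have a finite filtration with quotients of the form $\cK(\sZ_u)$. By (\ref{braid}) and (\ref{tri}), $\Xi_s*\cK(\sZ_u)$ is an extension of $\cK(\sZ_u)$ and $\cK(\sZ_{su})$ in one order or the other. So $\cF$ is stable under left convolution by $\Xi_s$ and by $\cK(\sT_\omega)$. Let $\mathcal P$ be the class of derived pullbacks of objects of $D^b\Coh(\widetilde\fg)$ under the first projection. By base change, $\mathcal P$ is stable under left convolution. Its objects are perfect, because $\widetilde\fg$ is regular.

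Step (c). Call $u$ \emph{good} if there is an exact sequence $0\to\mathcal Y\to\mathcal Q\to\cK(\sZ_u)\to0$ with $\mathcal Y\in\cF$ and $\mathcal Q\in\mathcal P$. By the remark after Lemma \ref{flag}, $w_0$ is good. If $u$ is good, so is $\omega u$. If moreover $\sZ_{su}=\sT_s\sZ_u$, then $su$ is good: the kernel of the surjection
\[
\Xi_s*\mathcal Q\longrightarrow\Xi_s*\cK(\sZ_u)\longrightarrow\cK(\sZ_{su})
\]
is an extension of $\cK(\sZ_u)$ by $\Xi_s*\mathcal Y$.

Now take $u=we^\xi$ with $\xi$ regular dominant. Then $\ell(uw_0)=\ell(u)-\ell(w_0)$, so we can write $u=\omega s_k\cdots s_1w_0$ with the lengths adding. They still add after right multiplication by a dominant $e^\zeta$. So every step from $w_0$ to $u$ has the sign $+$ in (\ref{braid}), and $u$ is good. The corresponding $\mathcal Q$ is perfect, and it is maximal Cohen--Macaulay since it lies in $\cF$. By the Auslander--Buchsbaum formula it is locally free.
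\end{proof}

Let $A$ be the local ring of $X$ at a closed point above $\fm_S$, and let $A_w=A/I_w$ be that of $X_w$ (possibly zero).

\begin{theorem}\label{purity}
Let $\cN$ be an $A$-module which is finite free over $S$, and let $\cN_w$ be the quotient of $A_w\otimes_A\cN$ by its torsion. Suppose that, for all $w$,

(i) $\cN_w$ is free over $S$;

(ii) $A_w\otimes^L_A\cN\to\cN_w$ is an isomorphism at every height one prime of $S$.

Then $A_w\otimes^L_A\cN\to\cN_w$ is an isomorphism for all $w$.
\end{theorem}
\begin{proof}
Write $(-)^\vee=\Hom_S(-,S)$. We have
\begin{equation}\label{dual}
\RHom_A(A_w,\cN^\vee)=\RHom_S(A_w\otimes^L_A\cN,S).
\end{equation}
In particular $\Hom_A(A_w,\cN^\vee)=\cN_w^\vee$, and there is an exact sequence
\[
0\to\cN^\vee/\cN_w^\vee\to\Hom_A(I_w,\cN^\vee)\to\Ext^1_A(A_w,\cN^\vee)\to0 .
\]
The first term is free by (i), and the second is torsion free. The third vanishes at all height one primes, by (ii) and (\ref{dual}). A free module is the intersection of its localisations at these primes, so the third term is zero. This holds for all $w$. Proposition \ref{syz} and dimension shifting now give $\Ext^i_A(A_w,\cN^\vee)=0$ for all $i>0$ and all $w$.

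A free resolution of $A_w$ represents $A_w\otimes_A^L\cN$ by a complex of finite free $S$-modules. We have shown that its dual is an infinite right resolution of $\cN_w^\vee$. As $S$ has finite global dimension, all the kernels in this resolution are free, so it splits. Dualising again gives the result.
\end{proof}

\section{Fontaine's operator}\label{s4}
\subsection{The map to the Steinberg variety}
Let $D$ be a $(\varphi,\Gamma_K)$-module with integral Sen weights over a finite local $E$-algebra. Let $\bD(D)$ be the component of $D_{\pdR}(D)$ at the inclusion $K\subseteq E$. After extension of scalars to $K(\mu_{p^\infty})$, the module $D_{\pdR}(D)$ is the part of $D_{\mathrm{dif}}(D)$ on which the connection is nilpotent. The connection restricts to Fontaine's operator $\nu$, and the $t$-adic filtration restricts to the Hodge filtration. The Sen operator corresponds to $\nu-j$ on the graded piece of degree $j$.

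The functor $\bD$ is exact and compatible with tensor products and base change, and the graded pieces are free \cite{Fo}, \cite[\S\S 3.1--3.3]{BHS}. The pair $(\bD(D),\nu)$ depends only on $D[1/t]$, and $\nu=0$ if $D$ is de Rham.

Let $Y$ be a small affinoid neighbourhood of $x$ in the reduced union of the translates $z^{-\lambda_w}\cE$, lying above $\cU$. Let $\chi_Y$ be its universal character of $T$, and put $R=\widehat\co_{Y,x}$. By Lemma \ref{slope}, the ring $R_w=\widehat\co_{\cE,x_w}$ is reduced, so it is a quotient of $R$. We set $R_w=0$ if $x_w\notin\cE$. We may assume that the translates of the points in Lemma \ref{slope}(2) are Zariski dense in $Y$. By Hypothesis \ref{Gal}(a) and this density, the Sen polynomials of $V\circ\rho$ over $R_w$ are those of $\bigoplus_\xi\cR((\chi_Yz^{\lambda_w})^\xi)$. In particular $\rho_\fm$ has integral Sen weights.

Apply $\bD$ to $D_\rig(V\circ\rho)$ over the artinian quotients of $R$ and pass to the limit. We get a filtered fibre functor over $R$, which we trivialise. It gives $\nu\in\fh\otimes R$. The filtration has type $-w_0(\lambda+\eta)$, which is regular, so it defines a Borel subalgebra $\fb_2$ containing $\nu$. The next proposition is a form of the construction of \cite{BHS}. Its use of Pl\"ucker relations follows \cite{CMQ}, where it is attributed to de Daruvar.

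\begin{proposition}\label{model}
There are a Borel subalgebra $\fb_1$ over $R$ and a lift of $\nu$ to $\widehat\fg\otimes R$ such that $(\nu,\fb_1,\fb_2)\in X(R)$, $\kappa_1=d\chi_Y$, and $\kappa_1=w\kappa_2$ over $R_w$. If $\rho_\fm$ is de Rham, then $\fb_1(x)$ is the unique flag that is stable under $W_K$ with induced character $\varphi_\chi$.
\end{proposition}
\begin{proof}
Step (a). Choose finitely many regular dominant $\xi_i$ generating $X^*(T_H)$, with irreducible representations $V_i$. Let $V_{ij}$ be the quotient of $V_i\otimes V_j$ by its component of highest weight $\xi_i+\xi_j$. By Kostant's form of the Pl\"ucker relations, the flag variety is the scheme of lines $l_i\subset V_i$ such that every $l_i\otimes l_j$ maps to zero in $V_{ij}$. Fix $k$ so large that, for all $w$,
\[
\cR_i:=t^k\cR(\chi_Y^{\xi_i})\subseteq\cR((\chi_Yz^{\lambda_w})^{\xi_i}).
\]
Cohomology of $(\varphi,\Gamma)$-modules is computed by perfect complexes in degrees $[0,2]$, compatibly with base change \cite[\S 4.4]{KPX}. So there are finite $\co(Y)$-modules $Q_i$ with
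\[
\Hom_{\varphi,\Gamma}(\cR_i,D_\rig(V_i\circ\rho)\otimes M)=\Hom(Q_i,M)
\]
for all finite $\co(Y)$-modules $M$. Define $Q_{ij}$ in the same way from $\cR_i\otimes\cR_j$ and $V_{ij}$. The tensor product of morphisms gives maps $Q_{ij}\to Q_i\otimes Q_j$. They cut out a closed subscheme $Y'\subset\prod_i\mathbb P(Q_i)$, projective over $\Spec\co(Y)$. Applying $\bD$, each artinian point of $Y'$ above $x$ gives a $\nu$-stable flag, and it is determined by this flag and its image in $Y$.

Step (b). We show that $Y'\to\Spec\co(Y)$ is surjective. Let $(\fm',\delta)$, with $\delta=\psi z^\mu$, be as in Lemma \ref{slope}(2) with $c'$ large. For a weight $\xi$ of $V_i$ or of $V_i\otimes V_j$, the valuation of $(\xi\circ\varphi_\psi)(p)$ is
\[
-\sum_{\sigma\in\Gal(K/\Q_p)}\langle\mu,\sigma\xi\rangle+O(1).
\]
So the highest weight has strictly smaller slope than all the others. By Hypothesis \ref{Gal}(b), it defines a line in $D_{\mathrm{pst}}(V_i\circ\rho_{\fm'})$. This line is killed by the monodromy operator, which lowers slopes. The product of two such lines vanishes in $D_{\mathrm{pst}}(V_{ij}\circ\rho_{\fm'})$, where its slope does not occur.

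By Hypothesis \ref{Gal}(a), at every embedding of $K$ the weight of $\delta^{\xi_i}$ is the largest Hodge--Tate weight of $V_i\circ\rho_{\fm'}$. So the map from $D_{\mathrm{pst}}(\cR(\delta^{\xi_i}))$ onto our line respects the filtrations. By \cite{Ber} it comes from a non-zero morphism $\cR(\delta^{\xi_i})\to D_\rig(V_i\circ\rho_{\fm'})$. Thus the image of $Y'$, which is closed, contains a Zariski dense set.

Step (c). We show that the fibre $Y'_x$ is one reduced point. After inverting $t$, the modules $D_\rig(V\circ\rho_\fm)$ and $\cR(\chi^\xi)$ generate a Tannakian category with fibre functor $\bD$. Its group $\mathcal G$ has homomorphisms to $H$ and to $T_H$; call the second one $\phi$. The module $\cR(\chi^\xi)[1/t]$ is trivial exactly when $\xi\circ\varphi_\chi=1$. So the image $T'$ of $\phi$ is the Zariski closure of $\varphi_\chi(W_K)$.

An artinian point of $Y'_x$ gives a flag fixed by $\mathcal G$, with induced character $\phi$. One such flag exists by (b), and we take it to be the standard one. By the Levi decomposition, after conjugating by a unipotent element of its stabiliser, the image of $\mathcal G$ in $H$ contains $T'$. As $\chi$ is regular, the centraliser of $T'$ is $T_H$. Hence the fixed scheme of $T'$ on the flag variety is the reduced set $W$, and only $1\in W$ has induced character $\phi$. This proves the claim. In the de Rham case, the same argument with $W_K$ in place of $\mathcal G$ gives the last sentence of the proposition.

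Step (d). By (c), $Y'_R\to\Spec R$ is a closed immersion. It is surjective and $R$ is reduced, so it is an isomorphism. This gives $\fb_1$. The operator $\nu$ acts on the $i$-th line by $\langle d\chi_Y,\xi_i\rangle$. Since $\widehat\fg\to\fh$ is surjective with central kernel, $\nu$ has a unique lift with $\kappa_1=d\chi_Y$.

Over $R_w$, the two descriptions of the Sen polynomials show that $w_0(\lambda+\eta)+\kappa_2$ and $ww_0(\lambda+\eta)+\kappa_1$ have the same image in $\mathrm{Lie}(T_H)/W$. The quotient map is \'etale at regular points, and $\kappa_1,\kappa_2$ have the same central component. So $\kappa_1=w\kappa_2$.
\end{proof}

Let $x_{\pdR}\in X(E)$ be the image of the closed point, and let $w_x$ be the relative position of its two flags. From now on $A=\co_{X,x_{\pdR}}$, so that we have a local homomorphism $A\to R$.

\subsection{Vanishing along the walls}
Let $r=\dim T_H$ and $n\geq1$. For large $l$, the module $D^+_{\mathrm{dif},l}(\fh\circ\rho)/t^{n+1}$ of the adjoint representation is finite projective over $K(\mu_{p^l})\otimes_{\Q_p}\co(\cU)$, and its formation commutes with base change \cite{BeCo}. Take its component at an embedding of $K(\mu_{p^l})$ in $E$ over $K$. Let $\cI_n\subseteq\co(\cU)$ be the $r$-th Fitting ideal of the cokernel of the connection on this component. At an artinian point with integral Sen weights, only the nilpotent part of the connection contributes. So the image of $\cI_n$ there, and hence also in $R$, generates the ideal
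\begin{equation}\label{fitt}
\Fitt_r\big(\coker(\nu\mid\Fil^0\bD/\Fil^{n+1}\bD)\big),\qquad \bD=\bD(D_\rig(\fh\circ\rho)).
\end{equation}

\begin{lemma}\label{ideal}
(1) Let $(\fm',\psi z^\mu)$ be a classical point above $\cU$ with $\langle\mu+\varrho,\beta^\vee\rangle=n$ for some root $\beta$. Then $\cI_n\subseteq\fm'$.

(2) In the notation of Lemma \ref{wall}, let $\fq$ be a prime of $A$ lying on $X_-\cap X_+$, and put $n=\langle\lambda_{w_+}+\varrho,\beta^\vee\rangle>0$. Then $\cI_nR_\fq=(h,b)R_\fq$.
\end{lemma}
\begin{proof}
In (1) we have $\nu=0$. The graded piece of degree $0$ has dimension $r$ and that of degree $n$ is non-zero, so the cokernel in (\ref{fitt}) has dimension $>r$.

For (2) we compute (\ref{fitt}) over $A_\fq$, with $\fb_2=w_-\widehat\fb$ and $\nu=\kappa_1-ab\beta+be_\beta$. The filtration is given by the cocharacter $-(\lambda_{w_-}+\eta)$, for which $e_\beta$ has degree $n$. The module $\Fil^0/\Fil^{n+1}$ is the sum of two $\nu$-stable submodules. The first is spanned by $\mathrm{Lie}(T_H)$ and $e_\beta$, and the second by the other root vectors. On the second, $\nu$ is invertible. On the first, its image is $(b,h-2ab)e_\beta$. So the cokernel is $A_\fq^r\oplus A_\fq/(h,b)$.
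\end{proof}

Let $\beta>0$ and $n\geq1$, and let $\Theta\in\mathrm U(\fg)$ be the Shapovalov element for $(\beta,n)$ \cite[\S 4.12]{Hu}. On the hyperplane $\langle\mu+\varrho,\beta^\vee\rangle=n$, it defines the embeddings $\Delta(\mu-n\beta)\subset\Delta(\mu)$ in a family. For $\mu\in X^*$ on this hyperplane, put
\[
\tD_\beta(\mu)=\coker\big(\Theta:\tD(\mu-n\beta)/h_\beta\to\tD(\mu)/h_\beta\big).
\]
The map is injective modulo $\fm_S$. So $\tD_\beta(\mu)$ is flat over $S/h_\beta$, with reduction $\Delta_\beta(\mu)=\Delta(\mu)/\Delta(\mu-n\beta)$.

When $\beta$ is not simple, the dominant weights need not be dense in the hyperplane. We reach this case by reflecting one simple root at a time, as in the classical comparison of annihilators of highest weight modules \cite[Kap.~5]{Ja}.

\begin{proposition}\label{kill}
For all $\fm'\in\cU$, all smooth $\psi$ and all $\mu\in X^*$ with $\langle\mu+\varrho,\beta^\vee\rangle=n$, the ideal $\cI_n$ annihilates $F_{\fm',\psi}(\tD_\beta(\mu))$.
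\end{proposition}
\begin{proof}
We use induction on the height of $\beta$. We may assume that $y=(\fm',\psi z^\mu)$ lies on $\cE$.

Step (a). Consider the vectors of $(\Pi^{\an})^{N_0}$ killed by the elements $h_\beta+\langle\varrho,\beta^\vee\rangle-n$ and $\Theta$ of $\mathrm U(\fg)$. They form a closed subspace. It is stable under $\cH$ and $T^+$, because the left ideal generated by these elements and $\fn$ is stable under $B$. Its finite slope part is dual to a coherent quotient $\cM_{\beta,n}$ of $\cM$. The completed stalk of $\cM_{\beta,n}$ at $y$ is $F_{\fm',\psi}(\tD_\beta(\mu))$, and similarly at every locally algebraic point of the hyperplane.

This stalk is free over $S/h_\beta$. Take $\cV\to\cW$ as in Theorem \ref{std}(2), with $\cV$ small and above $\cU$. Then $\cM_{\beta,n}(\cV)$ is free over $\co(\cW')$, where $\cW'\subset\cW$ is the hyperplane. So it suffices to show that $\cI_n$ kills its fibres at a Zariski dense subset of $\cW'$.

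Step (b). Let $c$ be as in Lemma \ref{slope}(1), and larger than the height of $n\beta$. If $\beta$ is not simple, fix a simple root $\alpha$ with $\langle\beta,\alpha^\vee\rangle>0$. Consider the weights $\psi z^{\mu_1}|_{T_0}\in\cW'$, with $\mu_1\in X^*$, such that:
\begin{itemize}
\item $|\langle\mu_1+\varrho,\gamma^\vee\rangle|>c$ for all roots $\gamma\neq\pm\beta$;
\item $\mu_1$ is dominant if $\beta$ is simple, and $\langle\mu_1+\varrho,\alpha^\vee\rangle<0$ otherwise.
\end{itemize}
These $\mu_1$ include all points of a congruence class that lie deep in a non-empty open cone of the hyperplane. So the weights are Zariski dense in $\cW'$.

The fibre at such a weight is a sum of spaces $F_1(\Delta_\beta(\mu_1))$, where $F_1=F_{\fm_1,\psi_1}$ and $(\fm_1,\psi_1z^{\mu_1})\in\cV$. By strong linkage, the only constituents $L(\mu_1-\gamma)$ of $\Delta(\mu_1)$ with $\gamma$ of height $\leq c$ are $L(\mu_1)$ and $L(\mu_1-n\beta)$. The second occurs once: its highest weight is maximal in the radical, and a space of homomorphisms between Verma modules has dimension at most one. By Lemma \ref{slope}(1),
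\[
F_1(\Delta_\beta(\mu_1))=F_1(L(\mu_1)).
\]

Step (c). If $\beta$ is simple, then $L(\mu_1)$ is finite dimensional. By Theorem \ref{std}(4), $F_1(L(\mu_1))$ is killed by $\fm_1$. If it is non-zero, the point is classical and $\cI_n\subseteq\fm_1$ by Lemma \ref{ideal}(1).

Otherwise put $\beta_2=s_\alpha\beta$ and $\mu_2=s_\alpha\cdot\mu_1=\mu_1+j\alpha$, where $j>0$. Then $\beta_2$ is a positive root of smaller height, $\beta_2\neq\alpha$, and $\langle\mu_2+\varrho,\beta_2^\vee\rangle=n$. The module $L(\mu_1)$ is a constituent of $\Delta(\mu_2)$. It is not a constituent of $\Delta(\mu_2-n\beta_2)$, since $j\alpha-n\beta_2$ is not a sum of positive roots. By exactness, $F_1(L(\mu_1))$ is a subquotient of $F_1(\tD_{\beta_2}(\mu_2))$, which is killed by $\cI_n$ by induction.
\end{proof}

\section{Companion constituents}\label{s5}
\subsection{Constructions}
Put $F=F_{\fm,\chi}$ and $\cN=F(\tP)$. This is a finite free $S$-module, and generically it is $\bigoplus_wF(\tD_w)$. So it is non-zero, and the action of $\cH$ and $T$ makes it an $R$-module, hence an $A$-module. The action of $Z$ through $A$ is its action as $\End(\tP)$, because the two agree generically by Proposition \ref{model}. The surjection $\tP\to\tN_w$ therefore identifies the module $\cN_w$ of Theorem \ref{purity} with $F(\tN_w)$.

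\begin{proposition}\label{tor}
For all $w\in W$ we have $A_w\otimes^L_A\cN\cong F(\tN_w)$.
\end{proposition}
\begin{proof}
We apply Theorem \ref{purity}. Condition (i) holds because $\tN_w$ is $S$-flat. For (ii), we localise at a prime $\fq$ of $A$ above a height one prime $\fp$ of $S$. If $\fq$ lies on only one component, then $A_{w,\fq}$ is $A_\fq$ or $0$ and there is nothing to prove. Otherwise we are in the situation of Lemma \ref{wall}. We drop $\fq$ from the notation and write $\pm$ for $w_\pm$.

The modules $A_+=A/\tau$ and $A_-=A/a$ have periodic free resolutions with differentials $\tau$ and $a$. We have $a=0$ and $\tau=h$ on $X_-$, while $\tau=0$ and $ab=h$ on $X_+$. Since $\cN$ is torsion free, it follows that
\[
\cN[a]=\ker(\cN\to\cN_+),\qquad\cN[\tau]=\ker(\cN\to\cN_-).
\]
So it suffices to prove that $\cN[a]=\tau\cN$ and $\cN[\tau]=a\cN$.

Let $P'$ be the summand of $\tP_\fp$ belonging to the pair $w_\pm$. The ordered filtration of $\tP$ and its dual give exact sequences
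\[
0\to\tN_{-,\fp}\to P'\to\tN_{+,\fp}\to0,\qquad 0\to\tD_{+,\fp}\to P'\to\tD_{-,\fp}\to0 .
\]
In the first, $\bV\tN_{-,\fp}$ is the ideal generated by $\tau$. As $\tN_-$ is a quotient of $\tP$, we get $\tN_{-,\fp}=\tau P'$. Applying $F$ gives $\cN[a]=\tau\cN$.

The second sequence gives $\cN[\tau]=F(\tD_+)$. This module maps injectively to $\cN_+=F(\tN_+)$; let $\cN'$ be its image. The $\fn$-invariants of $\tN_+/h$ all have weight $\lambda_+$. So modulo $h$, the map $\tD_{+,\fp}\to\tN_{+,\fp}$ factors through $\tD_\beta(\lambda_+)_\fp$. By Proposition \ref{kill} and Lemma \ref{ideal}(2),
\[
b\,\cN'\subseteq h\,\cN_+=ab\,\cN_+ .
\]
As $b$ divides $h$ on $X_+$, it is injective on $\cN_+$. Hence $\cN'\subseteq a\cN_+$. But $a\cN$ is contained in $\cN[\tau]$ and maps onto $a\cN_+$. So $\cN[\tau]=a\cN$.
\end{proof}

We define a local functor as follows. The additive functor $I\mapsto\cL(\bV I)_{x_{\pdR}}$ on $\cJ$ extends to a $Z$-linear triangulated functor
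\[
\cB_x:D^b(\tO_\lambda)\simeq K^b(\cJ)\longrightarrow D^b(A),
\]
with $\cB_x(\tP)=A$. It depends only on $\lambda$ and the point $x_{\pdR}$. Put $\overline A=A/\fm_S$ and $\overline A_w=A_w/\fm_S$.

\begin{theorem}\label{main}
The functor $\cB_x$ restricts to an exact functor from $\co_\lambda$ to maximal Cohen--Macaulay $\overline A$-modules (possibly zero), and $\cB_x(\nabla_w)\cong\overline A_w$. For $M\in\co_\lambda$ there is a functorial $R$-linear isomorphism
\[
F(M)\cong\cB_x(M)\otimes_A\cN .
\]
The same isomorphism holds for $S$-flat $M\in\tO_\lambda$, and $\cB_x(M)$ is then an $S$-flat $A$-module.
\end{theorem}
\begin{proof}
Let $I\in\cJ$. By Lemma \ref{flag}, $\cB_x(I)$ is filtered by modules $A_w$. By Proposition \ref{tor}, $\cB_x(I)\otimes^L_A\cN$ is then a free $S$-module in degree $0$. So it is the quotient of $\bV I\otimes_Z\cN$ by its torsion. The evaluation map $\bV I\otimes_Z\cN\to F(I)$ is surjective and generically bijective, as this holds with $\tN_w$ in place of $I$. So $F(I)$ is the same quotient. We obtain
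\begin{equation}\label{der}
\cB_x(M)\otimes^L_A\cN\cong F(M)
\end{equation}
for $M\in\cJ$, and hence for all $M\in D^b(\tO_\lambda)$.

Since $\cN\neq0$, Nakayama's lemma and (\ref{der}) show that $\cB_x(M)$ has no cohomology in positive degrees for $M\in\tO_\lambda$. For $I\in\cJ$, the Koszul complex gives $\cB_x(I/\fm_S)=\cB_x(I)/\fm_S$, a maximal Cohen--Macaulay $\overline A$-module. An object $M\in\co_\lambda$ has a finite right resolution by modules $I/\fm_S$, so $\cB_x(M)$ has no cohomology in negative degrees either. Thus $\cB_x$ is exact on $\co_\lambda$. Applying it to the same resolution and using the depth lemma, we see that $\cB_x(M)$ is maximal Cohen--Macaulay.

If $M$ is $S$-flat, then $\cB_x(M)\otimes_S^LE=\cB_x(M/\fm_S)$ lies in degree $0$, so $\cB_x(M)$ is an $S$-flat module. In particular $\cB_x(\tN_w)$ is a torsion free quotient of $A$. By $Z$-linearity it is generically the factor of index $w$. So it is $A_w$, and $\cB_x(\nabla_w)=\overline A_w$.
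\end{proof}

\begin{remark}
An exact functor on $\co_\lambda$ is determined by its value on $\tP/\fm_S$ as a module over $Z$, since every injective has a presentation by copies of $\tP/\fm_S$. The functor of \cite{Bez} used in \cite{HHS} is exact and sends this object to the structure sheaf, so $\cB_x$ should be thought of as its stalk at $x_{\pdR}$. We do not use this comparison.
\end{remark}

\subsection{Socle and multiplicities}
Put $m=\dim_E(\cN\otimes_RE)>0$. By Theorem \ref{main}, for $M\in\co_\lambda$,
\begin{equation}\label{dim}
\dim_E\Hom_\fg(M,\Pi^{\an}[\fm])^{N_0}[T^+=\chi]=\dim_E(F(M)\otimes_RE)=m\cdot\dim_E(\cB_x(M)\otimes_AE).
\end{equation}
The fibre of $X$ over $\fm_S$ is, as a set, the union of the conormal varieties of the $\widehat G$-orbits on the square of the flag variety. Let $\mathrm{Ch}_w$ be the characteristic variety of the intersection cohomology complex of the closure of the orbit $w$. We view it as a closed subset of this fibre.

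\begin{theorem}\label{socle}
Recall that $\chi$ is regular, that some $x_w$ lies on $\cE$, and that Hypothesis \ref{Gal} holds. Let $w\in W$.

(1) We have $\dim_E\Hom_G(C_w,\Pi^{\an}[\fm])=m\cdot\dim_E(\cB_x(L_w)\otimes_AE)$.

(2) If $\rho_\fm$ is de Rham, this number is non-zero if and only if $w\geq w_x$.

(3) In general, it is non-zero if and only if $x_{\pdR}\in\mathrm{Ch}_w$.

(4) If $\rho_\fm$ is de Rham, then $m=\dim_E\Hom_G(C_{w_0},\Pi^{\an}[\fm])$ is the dimension of the space of classical eigenforms at $x_{w_0}$.
\end{theorem}
\begin{proof}
(1) The representation $\Pi^{\an}[\fm]$ is very strongly admissible. By Emerton's adjunction \cite[Thm.~0.13]{Em2}, $\Hom_G(C_w,\Pi^{\an}[\fm])$ is the space of balanced $\chi z^{\lambda_w}$-eigenvectors in its Jacquet module. The polynomial functions on $N$ in the induced representation form the module $\nabla_w$. So an eigenvector is balanced exactly when the map $\Delta(\lambda_w)\to\Pi^{\an}$ that it defines kills the kernel of $\Delta(\lambda_w)\to\nabla_w$, that is, factors through $L_w$. Now apply (\ref{dim}).

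(2) If $w\not\geq w_x$, then $x_{\pdR}\notin X_w$, so $\cB_x(L_w)\subseteq\overline A_w=0$. Suppose $w\geq w_x$. Let $\zeta$ be the generic point of the locus where $\nu=0$ and the flags have relative position $w$. As $\nu(x)=0$, the point $\zeta$ specialises to $x_{\pdR}$, so it is a point of $\Spec\overline A$. It lies on $X_w$, and on no $X_v$ with $v<w$. For such $v$ we get $\cB_x(L_v)_\zeta\subseteq(\overline A_v)_\zeta=0$. By exactness, $\cB_x(L_w)_\zeta=(\overline A_w)_\zeta\neq0$.

(3) By \cite[\S 2.4]{BHS}, the cycle of the fibre of $X_w$ over $\fm_S$ is $\sum_v[\nabla_w:L_v]\,\mathrm{CC}_v$, where $\mathrm{CC}_v$ is the characteristic cycle with support $\mathrm{Ch}_v$. Here we use that the multiplicities are values of Kazhdan--Lusztig polynomials, so they are the same for $\fg$ and $\widehat\fg$. Their matrix is unitriangular, so the cycle of $\cB_x(L_w)$ is the germ of $\mathrm{CC}_w$. A maximal Cohen--Macaulay module is zero exactly when its cycle is zero.

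(4) The cycle $\mathrm{CC}_{w_0}$ is the smooth variety $\{\nu=0\}$ with multiplicity one. As $\cB_x(L_{w_0})$ has no embedded primes, it is a maximal Cohen--Macaulay module of rank one over the regular local ring of this variety at $x_{\pdR}$. So it is free of rank one over that ring, and (1) applies.
\end{proof}

Part (2) is the conjecture (\ref{conj}). Finally we count the overconvergent eigenforms. Let $\omega_w=\Hom_A(A_w,A)$. As $A$ is Gorenstein, this is the dualising module of $A_w$. Its minimal number of generators is the Cohen--Macaulay type of $X_w$ at $x_{\pdR}$.

\begin{theorem}\label{forms}
The completed stalk of $\cM$ at $x_w$ is $\omega_w\otimes_A\cN$. Hence
\[
\dim_EJ_B(\Pi^{\an}[\fm])[T=\chi z^{\lambda_w}]=m\cdot\dim_E(\omega_w\otimes_AE).
\]
In particular, if $\rho_\fm$ is de Rham, then every eigenform at $x_{w_0}$ is classical if and only if $X_{w_0}$ is Gorenstein at $x_{\pdR}$.
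\end{theorem}
\begin{proof}
The embedding $\tD_w\subset\tP$ has $S$-flat cokernel. By Theorem \ref{main}, $\cB_x(\tD_w)$ is therefore an ideal of $A$ with torsion free quotient. Generically it is the factor of index $w$. So it is the annihilator of $I_w$, which is $\omega_w$. The assertions follow from Theorem \ref{main} and Theorem \ref{socle}(4).
\end{proof}

\begin{remark}
For $\GL_3$, the type of $X_{w_0}$ is $2$ at a point with $\nu=0$ and $\fb_1=\fb_2$ \cite{HHS}. This gives back the powers of $2$ in the main theorem of that paper.
\end{remark}

\end{document}
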